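\documentclass[12pt]{amsart}
\usepackage[top=2cm,bottom=2cm,left=1.1in,right=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*),leftmargin=2.4em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\MN}{\mathcal{MN}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nd}{\operatorname{nd}}
\newcommand{\vol}{\operatorname{vol}}
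\newcommand{\Span}{\operatorname{span}}
\newcommand{\Veff}{V_{\mathrm{eff}}}
\newcommand{\Vdeg}{V_{\mathrm{deg}}}
\newcommand{\Vmov}{V_{\mathrm{mov}}}
\newcommand{\Vtan}{V_{\mathrm{tan}}}

\title[The kernel of an arbitrary product of nef classes]{The Kernel of an Arbitrary Product of $n-2$ Nef Classes on Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the kernel on $H^{1,1}$ of any product of $n-2$ nef classes on a compact K\"ahler $n$-fold, without assuming supercriticality. This gives all equality cases of the Khovanskii--Teissier inequality. The kernel is generated by prime divisors, by differences of modified nef classes in certain faces of the pseudo-effective cone, and by directions tangent to that cone. The description conjectured by Hu and Xiao has no term of the third kind, and we disprove it in every dimension $n\geq3$. For critical collections we prove it with modified nef classes, and in its original form when the classes are semiample.
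\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected compact K\"ahler manifold of dimension $n\geq3$, fix a K\"ahler class $\omega$, and put $H=H^{1,1}(M,\R)$. Cup products are written by juxtaposition, and classes of top degree are identified with their integrals. For a cohomology class $\Omega$, set $\ker\Omega=\{\alpha\in H:\Omega\alpha=0\}$. Given a collection $\fL=(L_1,\ldots,L_{n-2})$ of nef classes, write $\LL=L_1\cdots L_{n-2}$. Any two nef classes $A,B$ satisfy the Khovanskii--Teissier inequality
\begin{equation}\label{eq:KT}
(\LL AB)^2\geq(\LL A^2)(\LL B^2).
\end{equation}
When $\LL AB>0$, equality means that $A-cB\in\ker\LL$ for some $c>0$. The equality problem is thus the problem of describing $\ker\LL$.

The numerical dimension of a nef class is $\nd(L)=\max\{k:L^k\neq0\}$. For nonempty $I\subset\{1,\ldots,n-2\}$, put $L_I=\sum_{i\in I}L_i$. The collection $\fL$ is called
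\begin{enumerate}[label=(\roman*)]
\item \emph{subcritical} if $\nd(L_I)\geq|I|$ for all $I$, which is equivalent to $\LL\neq0$;
\item \emph{critical} if $\nd(L_I)\geq|I|+1$ for all $I$;
\item \emph{supercritical} if $\nd(L_I)\geq|I|+2$ for all $I$.
\end{enumerate}
Let $\Veff$ be the span of the classes $\{D\}$ of prime divisors with $\LL\{D\}=0$.

The linear model of the problem was solved by Panov~\cite{Panov}. Shenfeld--van Handel~\cite{SvH} solved it for convex polytopes, in all three ranges, and asked for the analogue in algebraic geometry. Hu--Xiao proved $\ker\LL=\Veff$ on projective manifolds when $\nd(L_i)\geq i+2$ for all $i$~\cite{HX1}, and for supercritical collections of semiample classes~\cite{HX2}. The supercritical projective case was then completed by Hu.

\begin{theorem}[Hu~\cite{Hu}]\label{thm:hu}
If $M$ is projective and $\fL$ is supercritical, then $\ker\LL=\Veff$.
\end{theorem}

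Without supercriticality, divisors do not suffice. A pair $(P,Q)$ is \emph{degenerate} for $\fL$ if
\begin{equation}\label{eq:degenerate}
\LL PQ=0,\qquad \LL\,\omega P=\LL\,\omega Q.
\end{equation}
Let $\Vdeg$ be the span of the classes $\mu_*(P-Q)$, where $\mu:\widetilde M\to M$ is a K\"ahler modification and $(P,Q)$ is a pair of nef classes on $\widetilde M$ that is degenerate for $\mu^*\fL$. Guided by the theorem of Shenfeld--van Handel, Hu and Xiao proposed the following answer in general.

\begin{conjecture}[Hu--Xiao {\cite[Section~1.2]{HX1}}]\label{conj:HX}
For every collection of $n-2$ nef classes on a compact K\"ahler $n$-fold, $\ker\LL=\Veff+\Vdeg$.
\end{conjecture}

As far as we know, no general result outside the supercritical range was available beyond the linear and toric models. This paper treats arbitrary collections.

We begin with a numerical criterion for pseudo-effectivity. Its constant depends only on $n$, so it remains useful when the K\"ahler class degenerates. By a \emph{test class} we mean a nonzero modified nef class or the class of a prime divisor.

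\begin{theorem}\label{thm:criterion}
Let $\eta$ be a K\"ahler class and $\alpha\in H$. Suppose that
\begin{equation}\label{eq:hypothesis}
|\alpha\,\eta^{n-2}\gamma|\leq\eta^{n-1}\gamma
\end{equation}
for every test class $\gamma$. Then $2^{n+1}\eta+\alpha$ and $2^{n+1}\eta-\alpha$ are pseudo-effective.
\end{theorem}

Let $\E$ and $\MN$ denote the pseudo-effective and modified nef cones. To a nef class $L$ we attach the vector spaces
\begin{align*}
F(L)&=\Span\{P\in\MN:L-P\in\E\},\\
T(L)&=\{\alpha\in H:\text{for each $\delta>0$ there is $t>0$ with }tL+\delta\omega\pm\alpha\in\E\}.
\end{align*}
The first is spanned by the modified nef classes in the smallest face of $\E$ containing $L$. The second is the largest linear subspace of the tangent cone of $\E$ at $L$. Define
\[
\Vmov=\sum_{I:\ \LL L_I^2=0}\{\alpha\in F(L_I):\LL\,\omega\alpha=0\},
\qquad
\Vtan=\sum_{I:\ \LL L_I=0}T(L_I).
\]
Applying Theorem~\ref{thm:criterion} to the classes $\eta=L+\eps\omega$ leads to our main result.

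\begin{theorem}\label{thm:main}
Let $\fL$ be any collection of $n-2$ nef classes on $M$ with $\LL\neq0$. Then
\[
\ker\LL=\Veff+\Vmov+\Vtan.
\]
\end{theorem}

\begin{corollary}\label{cor:KT}
Let $A,B$ be nef classes with $\LL AB>0$. Equality holds in \eqref{eq:KT} if and only if $A-cB\in\Veff+\Vmov+\Vtan$ for some $c>0$.
\end{corollary}

By Lemma~\ref{lem:hall} below, the sum defining $\Vtan$ is empty for critical collections. Both sums are empty for supercritical ones, so Theorem~\ref{thm:hu} is a special case.

We then turn to Conjecture~\ref{conj:HX}. It is false as stated, and Theorem~\ref{thm:main} shows what survives of it.

\begin{theorem}\label{thm:counterexample}
For every $n\geq3$ there are a projective $n$-fold, a collection of semiample divisor classes with $\LL\neq0$, and a divisor class in $\ker\LL$ that does not belong to $\Veff+\Vdeg$.
\end{theorem}

\begin{theorem}\label{thm:critical}
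Let $\fL$ be a critical collection of nef classes on $M$.
\begin{enumerate}
\item The space $\ker\LL$ is spanned by $\Veff$ and the differences $P-Q$ of degenerate pairs of modified nef classes on $M$.
\item If $M$ is projective and the $L_i$ are semiample divisor classes, then $\ker\LL=\Veff+\Vdeg$.
\end{enumerate}
\end{theorem}

Modified nef classes are limits of push-forwards of nef classes under modifications. We do not know whether this limit can be avoided for all critical collections, that is, whether (2) holds without semiampleness.

Our starting point is the method of Fu--Zhang--Zhang~\cite{FZZ} for the $2$-Hessian equation. They check positivity against all of $\E$ through the divisorial Zariski decomposition. They then use the Hodge index theorem to control the modified nef part and to confine the failure of uniform positivity to finitely many divisors. We use these steps in Section~\ref{sec:criterion} and Lemma~\ref{lem:finite}. Three other ideas are borrowed. Integrating the derivative of the volume up to the boundary of $\E$ is the method of inner parallel bodies of Bol~\cite{Bol} and Diskant~\cite{Diskant}, carried over to divisors by Boucksom--Favre--Jonsson~\cite{BFJ}. Correcting a kernel element by null divisors comes from~\cite{SvH,HX1}. The use of the purity theorem to separate the factors of $\LL$ follows Hu~\cite{Hu}, who did this in the supercritical case; see also Li--Zheng~\cite{LZ}. When $M$ is not projective, we rely on Tosatti's recent proof~\cite{Tosatti} that the volume is differentiable.

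Section~\ref{sec:prelim} collects the results we quote. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:criterion}. Section~\ref{sec:single} computes the kernels of the powers of one nef class, and Section~\ref{sec:mixed} deduces Theorem~\ref{thm:main}. Theorems~\ref{thm:counterexample} and~\ref{thm:critical} are proved in Section~\ref{sec:conjecture}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Positive cones and intersection forms}

We use the following facts from Boucksom~\cite{Boucksom}. The cone $\E$ is closed, and its slice $\{\gamma\in\E:\omega^{n-1}\gamma=1\}$ is compact. The convex cone $\MN$ is the closure of the set of push-forwards of K\"ahler classes under modifications. Each $\beta\in\E$ has a divisorial Zariski decomposition
\[
\beta=Z(\beta)+\{N(\beta)\},
\]
with $Z(\beta)\in\MN$ and $N(\beta)$ an effective real divisor. In particular, a linear inequality that holds on test classes holds on $\E$.

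A product of nef classes and at most one pseudo-effective class contains a closed positive current. Hence it vanishes exactly when its degree with respect to $\omega$ is zero. For nef classes, write $a\preceq b$ if $Cb-a$ is nef for some $C>0$, and $a\sim b$ if $a\preceq b\preceq a$. If such a product vanishes, it still vanishes when a factor $b$ is replaced by $a\preceq b$.

Let $\Omega$ be a product of $n-2$ nef classes, and set $q_\Omega(x,y)=\Omega xy$. The radical of $q_\Omega$ is $\ker\Omega$. By the mixed Hodge index theorem~\cite{DN} and continuity, $q_\Omega$ has at most one positive eigenvalue. We use this in the following form.

\begin{lemma}[Hodge index theorem]\label{lem:hodge}
Suppose that $y\notin\ker\Omega$, $q_\Omega(y,y)\geq0$ and $q_\Omega(x,y)=0$. Then $q_\Omega(x,x)\leq0$. If equality holds, then $x-ty\in\ker\Omega$ for some $t\in\R$, and $t=0$ when $q_\Omega(y,y)>0$.
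\end{lemma}

\begin{lemma}\label{lem:positive}
Let $P,Q\in\MN$ and $\gamma\in\E$, and let $D\neq D'$ be prime divisors.
\begin{enumerate}
\item We have $q_\Omega(P,\gamma)\geq0$ and $q_\Omega(\{D\},\{D'\})\geq0$.
\item If $q_\Omega(P,Q)=0$ and $q_\Omega(P,\omega)=q_\Omega(Q,\omega)$, then $P-Q\in\ker\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P=\mu_*\widetilde P$ with $\widetilde P$ K\"ahler, then $q_\Omega(P,\gamma)=\widetilde P\,\mu^*(\Omega\gamma)\geq0$. The general case is a limit of this one. The class $\{D\}\{D'\}$ is that of an effective cycle. This proves (1).

In (2), if $q_\Omega(P,\omega)=0$, then $\Omega P=\Omega Q=0$. Otherwise (1) and Lemma~\ref{lem:hodge} give $Q-tP\in\ker\Omega$, and pairing with $\omega$ gives $t=1$.
\end{proof}

Thus degeneracy of a modified nef pair does not depend on the choice of $\omega$, and $\Vdeg\subset\ker\LL$.

\begin{lemma}\label{lem:hall}
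Suppose that $\LL\neq0$, and let $k\in\{1,2\}$. Then $\LL L_I^k=0$ if and only if $I$ is contained in a set $J$ with $\nd(L_J)<|J|+k$.
\end{lemma}

\begin{proof}
By Hu--Xiao~\cite[Theorem~B]{HX0}, a product of at most $n$ nef classes vanishes if and only if some $r$ of its factors have a sum of numerical dimension less than $r$. For $\LL L_I^k$, such a subfamily must contain a copy of $L_I$, because $\LL\neq0$. Take for $J$ the union of $I$ and the indices of the $L_i$ in the subfamily. Conversely, $L_J^{|J|+k}=0$ and $I\subset J$ imply $\LL L_I^k=0$.
\end{proof}

\subsection{The volume function}

The volume is continuous on $H$ and is positive exactly on big classes. For a big class $\beta$, a K\"ahler class $\eta$ and an effective $\mu$-exceptional divisor $E$, one has~\cite{BoucksomVol,Boucksom}
\begin{equation}\label{eq:volume}
\vol(Z(\beta))=\vol(\beta)=\vol(\mu^*\beta+\{E\}),
\qquad
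(\beta\eta^{n-1})^n\geq\vol(\beta)(\eta^n)^{n-1}.
\end{equation}
A \emph{Fujita decomposition} of $\beta$ is an equality $\mu^*\beta=A+\{E\}$ on a K\"ahler modification, with $A$ nef and $E$ an effective real divisor. The movable intersection product $\langle\beta^{n-1}\rangle\in H^{n-1,n-1}(M,\R)$ of~\cite{BDPP} satisfies
\begin{equation}\label{eq:movable}
\langle\beta^{n-1}\rangle\,\eta=\sup A^{n-1}\mu^*\eta,
\end{equation}
the supremum being over all Fujita decompositions. This number does not decrease when a pseudo-effective class is added to $\beta$.

\begin{theorem}[Witt Nystr\"om~\cite{WN1,WN2}, Vu~\cite{Vu}, Tosatti~\cite{Tosatti}]\label{thm:derivative}
Let $\beta$ be a big class on a compact K\"ahler $n$-fold.
\begin{enumerate}
\item The volume is $C^1$ near $\beta$, and its derivative at $\beta$ in a direction $\gamma$ is $n\langle\beta^{n-1}\rangle\gamma$.
\item Let $D$ be a prime divisor. If $D$ lies in the non-K\"ahler locus of $\beta$, then $\langle\beta^{n-1}\rangle\{D\}=0$. Otherwise this number is the restricted volume of $\beta$ along $D$.
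\end{enumerate}
\end{theorem}

These are Corollaries~1.2 and~1.3 of~\cite{Tosatti}. The restricted volume is the supremum of $A^{n-1}\{\widetilde D\}$ over the Fujita decompositions in which $E$ does not contain the strict transform $\widetilde D$ of $D$; see~\cite{Matsumura}.

\subsection{Descent and purity}

The weight filtration of a nilpotent endomorphism $c$, centered at zero, is
\begin{equation}\label{eq:weight}
W_k(c)=\sum_{j\geq\max(0,-k)}c^j\bigl(\operatorname{Ker}c^{k+2j+1}\bigr).
\end{equation}

\begin{theorem}[Cattani--Kaplan~\cite{CK}, Cattani--Kaplan--Schmid~\cite{CKS}]\label{thm:CKS}
Let $\Omega$ be a product of $m\leq n-3$ nef classes, and let $H$ act by multiplication on $R=\bigoplus_p\Omega\,H^{p,p}(M,\R)$.
\begin{enumerate}
\item For every K\"ahler class $\eta$, we have $\ker(\Omega\eta)=\ker\Omega$.
\item For nef classes $a,b$, the filtration $W=W(sa+tb)$ of $R$ is independent of $s,t>0$. Both $a$ and $b$ map $W_k$ into $W_{k-2}$.
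\item Every cohomology class at the middle term of the complex
\[
R\longrightarrow aR\oplus bR\longrightarrow abR,\qquad v\mapsto(av,bv),\quad(x,y)\mapsto ay-bx,
\]
has a representative in $aW_1\oplus bW_1$.
\end{enumerate}
\end{theorem}

Let us indicate how the cited theorems apply; they are restated in a convenient form in~\cite[Section~3]{Cattani}. The descent lemma \cite[(1.16)]{CKS}, used $m$ times, shows that $R$ is a Hodge--Lefschetz module of weight $n-m$ polarized by every K\"ahler class. Its hard Lefschetz property gives (1). Let $\mathcal F$ be its Hodge filtration. Since $R$ is split over $\R$, the filtration $\exp(\xi+\ii\eta)\mathcal F$ is a polarized Hodge structure whenever $\xi\in H$ and $\eta$ is K\"ahler. Hence $\exp(z_1a+z_2b)\exp(\ii\omega)\mathcal F$ is a nilpotent orbit. For this orbit, (2) is the theorem of~\cite{CK}, and (3) is the purity theorem \cite[(1.13)]{CKS}, also proved by Kashiwara--Kawai~\cite{KK}.

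\section{A numerical criterion for a pseudo-effective class}\label{sec:criterion}

The proof of Theorem~\ref{thm:criterion} rests on an upper bound for the derivative of the volume along a test class.

\begin{lemma}\label{lem:key}
Let $\beta$ be big, $\eta$ K\"ahler, and $\gamma$ a test class. Then
\[
\langle\beta^{n-1}\rangle\gamma\leq
\left(\frac{\beta\,\eta^{n-2}\gamma}{\eta^{n-1}\gamma}\right)_+^{n-1}\eta^{n-1}\gamma,
\]
where $x_+=\max(x,0)$.
\end{lemma}

\begin{proof}
Let first $\gamma=\{D\}$. By Theorem~\ref{thm:derivative}(2), it is enough to bound $A^{n-1}\{\widetilde D\}$ for a Fujita decomposition $\mu^*\beta=A+\{E\}$ in which $E$ does not contain $\widetilde D$. Put $s_j=A^j(\mu^*\eta)^{n-1-j}\{\widetilde D\}$. Lemma~\ref{lem:positive}(1) and the Khovanskii--Teissier inequalities on a resolution of $\widetilde D$ give
\begin{equation}\label{eq:sj}
s_0=\eta^{n-1}\gamma,\qquad 0\leq s_1\leq\beta\,\eta^{n-2}\gamma,\qquad s_{n-1}\leq(s_1/s_0)^{n-1}s_0.
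\end{equation}
This is the required bound.

For $\gamma\in\MN$, continuity allows us to assume $\gamma=\pi_*\gamma'$, where $\pi$ is a modification and $\gamma'$ is K\"ahler. Then $\pi^*\gamma-\gamma'$ is a combination of $\pi$-exceptional prime divisors. By \eqref{eq:volume}, the derivative of the volume at $\pi^*\beta$ along each of them is zero. Theorem~\ref{thm:derivative}(1) therefore gives
\[
\langle\beta^{n-1}\rangle\gamma=\langle(\pi^*\beta)^{n-1}\rangle\pi^*\gamma=\langle(\pi^*\beta)^{n-1}\rangle\gamma'.
\]
For a Fujita decomposition $\mu^*\pi^*\beta=A+\{E\}$, the numbers $s_j=A^j(\mu^*\pi^*\eta)^{n-1-j}\mu^*\gamma'$ again satisfy \eqref{eq:sj}. We conclude by \eqref{eq:movable}.
\end{proof}

The next theorem contains Theorem~\ref{thm:criterion} and adds a second-order bound on the negative part.

\begin{theorem}\label{thm:estimate}
Assume \eqref{eq:hypothesis} for all test classes, and put $K=2^{n+1}$. Then $K\eta\pm\alpha\in\E$. Moreover, there is a constant $C_n$ depending only on $n$ such that
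\begin{equation}\label{eq:negative}
\eta^{n-1}\{N(\eta+s\alpha)\}\leq C_ns^2\,\eta^n,\qquad 0\leq s\leq\frac1{2K}.
\end{equation}
\end{theorem}

\begin{proof}
After scaling $\eta$ and $\alpha$ by the same factor, we have $\eta^n=1$. Taking $\gamma=\eta$ in \eqref{eq:hypothesis} shows that $\ell=\eta^{n-1}\alpha$ lies in $[-1,1]$. We may assume $\alpha\neq0$.

Let $\sigma>0$ be the largest number with $\eta\pm\sigma\alpha\in\E$. We must prove $\sigma\geq1/K$, so assume $\sigma<1$. One of these two classes is not big, and by symmetry we may take it to be $\eta-\sigma\alpha$. Set $\chi=\eta+\sigma\alpha\in\E$ and
\[
\beta_t=\eta-t\chi=(1-2t)\eta+t(\eta-\sigma\alpha).
\]
This class is big for $0\leq t<1/2$, and $\vol(\beta_{1/2})=0$. By \eqref{eq:hypothesis} and Lemma~\ref{lem:key},
\[
\langle\beta_t^{n-1}\rangle\gamma\leq\bigl(1-(1-\sigma)t\bigr)^{n-1}\eta^{n-1}\gamma
\]
for every test class $\gamma$. The inequality is linear in $\gamma$, so the divisorial Zariski decomposition extends it to $\gamma=\chi$. Since $\eta^{n-1}\chi\leq1+\sigma$, we obtain
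\[
1=n\int_0^{1/2}\langle\beta_t^{n-1}\rangle\chi\,dt
\leq\frac{1+\sigma}{1-\sigma}\left(1-\Bigl(\frac{1+\sigma}2\Bigr)^n\right)
\leq\frac{1+\sigma}{1-\sigma}(1-2^{-n}).
\]
Thus $2\sigma\geq2^{-n}$, which is the first assertion.

Now let $0\leq s\leq1/(2K)$, and let $C$ denote constants depending only on $n$. The class $\eta+s\alpha=(1-Ks)\eta+s(K\eta+\alpha)$ is big. Put
\[
\Gamma_s=\langle(\eta+s\alpha)^{n-1}\rangle,\qquad \Delta_s=(1+s)^{n-1}\eta^{n-1}-\Gamma_s.
\]
By Lemma~\ref{lem:key}, $\Delta_s$ is nonnegative on test classes, hence on $\E$. Monotonicity gives $\Gamma_s\eta\geq(1-Ks)^{n-1}$, so $\Delta_s\eta\leq Cs$. Pairing $\Delta_s$ with $K\eta\pm\alpha$ gives $|\Delta_s\alpha|\leq Cs$. Therefore $\Gamma_s\alpha\geq\ell-Cs$, and integration yields
\[
\vol(\eta+s\alpha)\geq1+n\ell s-Cs^2\geq(1+\ell s)^n-Cs^2.
\]
Let $w=1+\ell s$ and $z=\eta^{n-1}Z(\eta+s\alpha)$. Then $0\leq z\leq w$ and $w\geq1/2$, while \eqref{eq:volume} gives $w^n-z^n\leq Cs^2$. Hence $w-z\leq Cs^2$, which is \eqref{eq:negative}.
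\end{proof}

\begin{remark}
Condition \eqref{eq:hypothesis} says that both classes $(\eta\pm\alpha)\eta^{n-2}$ lie in the closure of the Gauduchon cone. In particular, it holds if $\eta+\alpha$ and $\eta-\alpha$ satisfy the numerical conditions of \cite[Theorem~1.4]{FZZ} with respect to $\eta$.
\end{remark}

\section{Powers of one nef class}\label{sec:single}

Fix a nef class $L$, and put $\nu=\nd(L)$ and $L_\eps=L+\eps\omega$. Let $\N_m$ be the span of the classes of prime divisors $D$ with $L^m\{D\}=0$.

\begin{theorem}\label{thm:single}
Let $1\leq m\leq n-2$ and $\alpha\in\ker L^m$.
\begin{enumerate}
\item If $\nu\geq m+2$, then $\alpha\in\N_m$.
\item If $\nu=m+1$, then $\alpha\in\N_m+F(L)$.
\item If $\nu=m$, then $\alpha\in T(L)$.
\end{enumerate}
\end{theorem}

The first two cases need two lemmas, in which $\nu\geq2$. Write
\[
d_k(\gamma)=L^k\omega^{n-1-k}\gamma,\qquad q_k(x,y)=L^k\omega^{n-2-k}xy.
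\]
Then $q_k(\gamma,\omega)=d_k(\gamma)$ and $q_k(\gamma,L)=d_{k+1}(\gamma)$. For $0\leq k\leq\nu-2$ we have $q_k(L,L)>0$, so Lemma~\ref{lem:hodge} gives
\begin{equation}\label{eq:drop}
d_k(\gamma)>0,\quad d_{k+1}(\gamma)=0\quad\Longrightarrow\quad q_k(\gamma,\gamma)<0.
\end{equation}
Let $S$ be the set of prime divisors $D$ with $L^{\nu-1}\{D\}=0$. Finiteness of such sets appears in~\cite{HX1}. We also need a uniform gap, as in the boundary case of~\cite{FZZ}.

\begin{lemma}\label{lem:finite}
The set $S$ is finite. There is $c_0>0$ such that $d_{\nu-1}(\gamma)\geq c_0d_0(\gamma)$ whenever $\gamma\in\MN$ or $\gamma$ is the class of a prime divisor not in $S$.
\end{lemma}

\begin{proof}
It suffices to find $c>0$ such that $d_{\nu-1}\geq c\,d_0$ on $\MN$ and on all but finitely many prime divisors. Suppose there is none. Then we have classes $\gamma_j$ with $d_0(\gamma_j)=1$ and $d_{\nu-1}(\gamma_j)\to0$, which are either all modified nef or positive multiples of the classes of pairwise distinct prime divisors. After passing to a subsequence, $\gamma_j\to\gamma\in\E$. By Lemma~\ref{lem:positive}(1),
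\[
q_k(\gamma,\gamma)=\lim_jq_k(\gamma_j,\gamma_{j+1})\geq0
\]
for all $k$. But $d_0(\gamma)=1$ and $d_{\nu-1}(\gamma)=0$, so \eqref{eq:drop} applies for some $k\leq\nu-2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:correction}
Let $1\leq m\leq\nu-1$ and $\alpha\in\ker L^m$. For small $\eps>0$ there are classes $\alpha_\eps\in\alpha+\N_{\nu-1}$ with
\begin{equation}\label{eq:orthogonal}
\alpha_\eps L_\eps^{n-2}\{D\}=0,\qquad D\in S,
\end{equation}
which converge as $\eps\to0$ to a class $\alpha_0\in\alpha+\N_m$.
\end{lemma}

\begin{proof}
Write $S=\{D_1,\ldots,D_r\}$. Let $k_j\leq\nu-2$ be the largest $k$ with $L^k\{D_j\}\neq0$. Then
\[
L_\eps^{n-2}\{D_j\}=\binom{n-2}{k_j}\eps^{n-2-k_j}\bigl(L^{k_j}\omega^{n-2-k_j}\{D_j\}+O(\eps)\bigr).
\]
For $\alpha_\eps=\alpha+\sum_ix_i\{D_i\}$, condition \eqref{eq:orthogonal} is a linear system in $x$. After its rows are rescaled, it converges to
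\begin{equation}\label{eq:limit-system}
\sum_iq_{k_j}(\{D_i\},\{D_j\})\,x_i=-q_{k_j}(\alpha,\{D_j\}),\qquad1\leq j\leq r.
\end{equation}
The coefficient of $x_i$ in row $j$ vanishes if $k_i<k_j$. So the matrix is block triangular, with one diagonal block for each value $k$ of the $k_i$. Let $y\neq0$ be a vector supported on such a block, and put $E=\sum y_i\{D_i\}$ and $E^+=\sum|y_i|\{D_i\}$. Lemma~\ref{lem:positive}(1) and \eqref{eq:drop} give
\[
q_k(E,E)\leq q_k(E^+,E^+)<0.
\]
Thus \eqref{eq:limit-system} is invertible. Hence $\alpha_\eps$ exists for small $\eps$ and converges.

The rows of \eqref{eq:limit-system} with $k_j\geq m$ have zero right-hand side, and they form an invertible system in the $x_i$ with $k_i\geq m$. These $x_i$ vanish, so $\alpha_0-\alpha\in\N_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Assume first that $\nu\geq m+1$, and take $\alpha_\eps$ from Lemma~\ref{lem:correction}. Since $L^{\nu-1}\alpha_\eps=0$,
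\[
\Theta_\eps:=\eps^{\nu-n}\alpha_\eps L_\eps^{n-2}\longrightarrow
\Theta_0:=\binom{n-2}{\nu-2}\alpha_0L^{\nu-2}\omega^{n-\nu}.
\]
Put $\|\Theta\|=\max\{|\Theta\gamma|:\gamma\in\E,\ d_0(\gamma)=1\}$, and fix any $\delta>\|\Theta_0\|/c_0$. Let $\eps$ be so small that $\|\Theta_\eps\|\leq\delta c_0$. For every $\gamma$ as in Lemma~\ref{lem:finite},
\[
|\alpha_\eps L_\eps^{n-2}\gamma|\leq\delta c_0\eps^{n-\nu}d_0(\gamma)
\leq\delta\eps^{n-\nu}d_{\nu-1}(\gamma)\leq\delta L_\eps^{n-1}\gamma.
\]
On the remaining test classes the left-hand side is zero by \eqref{eq:orthogonal}. Hence Theorem~\ref{thm:estimate} applies to $L_\eps$ and $\alpha_\eps/\delta$. Letting $\eps\to0$, we get
\begin{equation}\label{eq:dominated}
K\delta L\pm\alpha_0\in\E.
\end{equation}

In case (1), $L^m\alpha_0=0$ gives $\Theta_0=0$. So $\delta>0$ is arbitrary, and $\pm\alpha_0\in\E$. Thus $\alpha_0=0$ and $\alpha\in\N_m$.

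In case (2), rescale $\alpha$ so that $\delta=1$, and fix $0<s\leq1/(2K)$. Write the divisorial Zariski decomposition as
\[
L_\eps+s\alpha_\eps=Z_\eps+\{N'_\eps\}+\{N''_\eps\},
\]
where $N'_\eps$ consists of the components in $S$ and $N''_\eps$ of the others. By Lemma~\ref{lem:finite} and \eqref{eq:negative},
\[
c_0\eps^{n-\nu}d_0(\{N''_\eps\})\leq L_\eps^{n-1}\{N''_\eps\}\leq C_ns^2L_\eps^n\leq Cs^2\eps^{n-\nu},
\]
with $C$ independent of $s$ and $\eps$. The three summands lie in $\E$ and have bounded sum, so they converge along a sequence $\eps\to0$. This gives
\[
L+s\alpha_0=P_s+x_s+y_s,\qquad P_s\in\MN,\quad x_s\in\N_m\cap\E,\quad y_s\in\E,\quad y_s=O(s^2).
\]
By \eqref{eq:dominated}, $2L-P_s=(L-s\alpha_0)+x_s+y_s\in\E$. So $P_s$ and $L$ both belong to $F(L)$, and $\alpha_0-y_s/s\in\N_m+F(L)$. Letting $s\to0$ proves (2).

In case (3), rescale $\alpha$ so that $\omega\pm\alpha$ are K\"ahler. Put $\chi=L_\eps+\eps\alpha$, which is K\"ahler, and $a_j=\chi^jL_\eps^{n-j}/L_\eps^n$. Since $L^\nu\alpha=0$ and $L^\nu\neq0$,
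\[
\alpha L_\eps^{n-1}=O(\eps^{n-\nu}),\qquad\alpha^2L_\eps^{n-2}=O(\eps^{n-\nu-1}),\qquad L_\eps^n\geq c\,\eps^{n-\nu}
\]
for some $c>0$. Hence $a_1,a_2\to1$ as $\eps\to0$. Let $r_\eps$ be the largest $t$ with $L_\eps-t\chi\in\E$. Integrating Lemma~\ref{lem:key} with $\beta=L_\eps-t\chi$, $\eta=L_\eps$ and $\gamma=\chi$, we find
\[
1\leq na_1\int_0^{r_\eps}\Bigl(1-\frac{a_2}{a_1}t\Bigr)_+^{n-1}dt
=\frac{a_1^2}{a_2}\left(1-\Bigl(1-\frac{a_2}{a_1}r_\eps\Bigr)_+^n\right).
\]
It follows that $\liminf r_\eps\geq1$. Given $\delta>0$, we therefore have $(1+\delta)L_\eps-\chi\in\E$ for small $\eps$. Dividing by $\eps$ gives $(\delta/\eps)L+\delta\omega-\alpha\in\E$. The same holds for $-\alpha$, so $\alpha\in T(L)$.
\end{proof}

\section{The mixed case}\label{sec:mixed}

Write $V(\fL)=\Veff+\Vmov+\Vtan$. The inclusion $V(\fL)\subset\ker\LL$ follows from the next lemma.

\begin{lemma}\label{lem:easy}
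Let $\Omega\neq0$ be a product of $n-2$ nef classes, and let $L$ be nef.
\begin{enumerate}
\item If $\Omega L^2=0$, then $q_\Omega$ vanishes on $F(L)\times F(L)$, and
\[
\{\alpha\in F(L):\Omega\,\omega\alpha=0\}=F(L)\cap\ker\Omega.
\]
\item If $\Omega L=0$, then $T(L)\subset\ker\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P,Q\in\MN$ with $L-P,L-Q\in\E$. By Lemma~\ref{lem:positive}(1),
\[
0\leq q_\Omega(P,Q)\leq q_\Omega(P,L)\leq q_\Omega(L,L)=0.
\]
The rest of (1) is Lemma~\ref{lem:hodge} with $y=\omega$. For (2), let $\alpha\in T(L)$ and let $\eta$ be K\"ahler. Then $|q_\Omega(\alpha,\eta)|\leq\delta q_\Omega(\omega,\eta)$ for all $\delta>0$, and K\"ahler classes span $H$.
\end{proof}

For the reverse inclusion, we change two factors of $\LL$ at a time.

\begin{lemma}\label{lem:two}
Let $\Omega$ be a product of $n-4$ nef classes, and let $a,b,c$ be nef with $c\sim a+b$. Put $U=\ker(c^2\Omega)$ if $c^4\Omega\neq0$, and $U=\ker(c^2\Omega)+\R c$ if $c^4\Omega=0$.
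\begin{enumerate}
\item We have $\ker(ab\Omega)\subset\ker(a\Omega)+\ker(b\Omega)+U$.
\item We have $ab\Omega\,U\subset\R c^3\Omega$. If $c^4\Omega\neq0$, then $ab\Omega\,U=0$.
\item If $ab\Omega\neq0$ and $c^3\Omega\neq0$, then $abc\Omega\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=\bigoplus R^p$, with $R^p=\Omega H^{p,p}(M,\R)$. For small $\eps>0$, both $c$ and $a+b$ are positive combinations of the nef classes $c-\eps(a+b)$ and $a+b-\eps c$. By Theorem~\ref{thm:CKS}(2), they define the same filtration $W$ of $R$. Formula \eqref{eq:weight} shows that each $W_k$ is a graded subspace and that $W_1\cap R^1=\Omega U$. It also shows that $W_{-3}\cap R^3$ is zero if $c^4\Omega\neq0$, and is $\R c^3\Omega$ otherwise. Since $abW_1\subset W_{-3}$, this proves (2).

Let $v=\Omega\alpha$ with $\alpha\in\ker(ab\Omega)$. Then $(av,0)$ is a cocycle in Theorem~\ref{thm:CKS}(3). So there are $u\in R$ and $w,w'\in W_1$ with $av=au+aw$ and $0=bu+bw'$. In the decomposition
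\[
v=(v-u-w)+(u+w')+(w-w'),
\]
the first term is killed by $a$, the second is killed by $b$, and the third lies in $W_1$. Taking components in $R^1$ proves (1).

For (3), suppose that $ab\Omega\neq0$ and $abc\Omega=0$. Then $a^2b\Omega=ab^2\Omega=0$. Lemma~\ref{lem:hodge}, applied to the product $a\omega\Omega$ with $x=a$ and $y=b$, gives $a^3\omega\Omega\leq0$. Hence $a^3\Omega=0$, and likewise $b^3\Omega=0$. Thus $(a+b)^3\Omega=0$, and so $c^3\Omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a nef class $a$, let $e(a)\leq\dim H$ be the dimension of the span of the nef classes $x\preceq a$. If $a\preceq b$, then $e(a)\leq e(b)$. In case of equality, $b$ is a difference of two nef classes $\preceq a$, so $a\sim b$.

Suppose that the theorem fails on $M$. Consider the counterexamples $\fL$ for which $\sum_ie(L_i)$ is maximal. Each has a non-K\"ahler entry, since otherwise $\ker\LL=0$. Among them, choose one in which a non-K\"ahler class $a$ is repeated the largest possible number $m$ of times.

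If all other entries are K\"ahler, then $\ker\LL=\ker a^m$ by Theorem~\ref{thm:CKS}(1). Moreover $\nd(a)\geq m$. We have $\LL a^2=0$ if $\nd(a)=m+1$, and $\LL a=0$ if $\nd(a)=m$. So Theorem~\ref{thm:single} and Lemma~\ref{lem:easy} give $\ker\LL\subset V(\fL)$, a contradiction.

We may thus assume that $L_1=a$ and that $L_2=b\neq a$ is not K\"ahler. Put $\Omega=L_3\cdots L_{n-2}$. Let $c=a$ if $a\sim b$, and $c=a+b$ otherwise. Let $\fL'$ be any of the three collections obtained from $\fL$ by replacing $(a,b)$ with
\[
(a,\omega),\qquad(\omega,b),\qquad(c,c).
\]
Then $L_i\preceq L_i'$ for all $i$, so $\LL'\neq0$. Either $\sum e(L_i')>\sum e(L_i)$, or the sums agree and $a$ occurs $m+1$ times in $\fL'$. By the choice of $\fL$,
\begin{equation}\label{eq:induction}
\ker\LL'=V(\fL').
\end{equation}

We compare $V(\fL')$ with $V(\fL)$. A prime divisor killed by $\LL'$ is killed by $\LL$. If $\LL'(L'_I)^k=0$ with $k\in\{1,2\}$, then $L_I'$ has no summand $\omega$. Hence $L'_I\sim L_J$ for some $J$, and $\LL L_J^k=0$. The spaces $F(L)$ and $T(L)$ depend only on the $\sim$-class of $L$. It follows that $\Veff(\fL')$ and $\Vtan(\fL')$ lie in $V(\fL)$, and that $\Vmov(\fL')$ is a sum of spaces
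\begin{equation}\label{eq:summand}
F(L_J)\cap\ker\LL',\qquad\text{with }\LL L_J^2=0.
\end{equation}
Together with \eqref{eq:induction}, this shows that
\begin{equation}\label{eq:transfer}
\ker\LL'\subset\ker\LL\quad\Longrightarrow\quad\ker\LL'\subset V(\fL).
\end{equation}

By Theorem~\ref{thm:CKS}(1), the first two choices of $\fL'$ have kernels $\ker(a\Omega)$ and $\ker(b\Omega)$. These lie in $\ker\LL$, hence in $V(\fL)$. Lemma~\ref{lem:two}(1) now gives
\begin{equation}\label{eq:almost}
\ker\LL\subset V(\fL)+U.
\end{equation}
From now on, $\LL'=c^2\Omega$. If $c^4\Omega\neq0$ or $c^3\Omega=0$, then $U=\ker\LL'$, and $U\subset\ker\LL$ by Lemma~\ref{lem:two}(2). In this case \eqref{eq:transfer} and \eqref{eq:almost} give a contradiction.

It remains to treat $c^4\Omega=0$ and $c^3\Omega\neq0$. By Lemma~\ref{lem:two}(2) and~(3), $\LL c$ is a nonzero multiple of $c^3\Omega$, and so $\LL c^2=0$. Let $\alpha$ lie in one of the spaces \eqref{eq:summand}. By Lemma~\ref{lem:two}(2), $\alpha-tc\in\ker\LL$ for some $t\in\R$. If $t=0$, then $\alpha\in V(\fL)$. If $t\neq0$, Lemma~\ref{lem:easy}(1) gives
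\[
0=\LL(\alpha-tc)L_J=-t\,\LL cL_J.
\]
Thus $\LL(L_J+c)^2=0$. For $J'=J\cup\{1,2\}$ we have $L_{J'}\sim L_J+c$, so
\[
\alpha-tc\in F(L_{J'})\cap\ker\LL\subset V(\fL).
\]
We have shown that $V(\fL')\subset V(\fL)+\R c$. By \eqref{eq:induction} and \eqref{eq:almost}, $\ker\LL\subset V(\fL)+\R c$. Since $V(\fL)\subset\ker\LL$ and $c\notin\ker\LL$, we conclude that $\ker\LL=V(\fL)$. This last contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KT}]
If equality holds, then $\LL B^2>0$. For $c=\LL AB/\LL B^2$, the class $A-cB$ is isotropic and orthogonal to $B$ for $q_\LL$. It lies in $\ker\LL$ by Lemma~\ref{lem:hodge}. Conversely, $A-cB\in\ker\LL$ clearly gives equality. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Consequences for the Hu--Xiao conjecture}\label{sec:conjecture}

\subsection{A counterexample}

Let $X=(\mathbb C/\mathbb Z[\ii])^2$, and let $G$ be the quaternion group of order eight generated by
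\[
(z_1,z_2)\mapsto(\ii z_1,-\ii z_2),\qquad(z_1,z_2)\mapsto(z_2,-z_1).
\]
It acts irreducibly on $\mathbb C^2$, and each nontrivial element has finitely many fixed points on $X$. Let $B$ be a general very ample curve on $X/G$, and let $\iota:C\hookrightarrow X$ be its preimage. Then $C$ is smooth and connected, and $G$ acts freely on $C$. The quotient
\[
M=(C\times X)/G
\]
is a smooth projective threefold, with a smooth fibration $M\to B$ whose fibers are isomorphic to $X$. Let $L$ be the class of a fiber, and let $\theta$ be the class of $\ii\sum_jdz_j\wedge d\bar z_j$. By the K\"unneth formula and Schur's lemma,
\[
H=\R L\oplus\R\theta\oplus H_0,
\]
where $H_0$ is the real $(1,1)$-part of $(H^1(C)\otimes H^1(X))^G$. The invariant form
\[
\ii\sum_j\bigl(\iota^*dz_j\wedge d\bar z_j+dz_j\wedge\iota^*d\bar z_j\bigr)
\]
defines a nonzero class $u_0\in H_0$. This class is rational, because $2u_0$ is the difference of the pull-backs of $\ii\sum dz_j\wedge d\bar z_j$ by the maps $(x,z)\mapsto z\pm\iota(x)$. Classes $u,u'\in H_0$ restrict to zero on every fiber, and counting degrees on $C$ and $X$ gives
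\begin{equation}\label{eq:degrees}
Lu=0,\qquad u^2u'=0,\qquad\theta^2u=0.
\end{equation}
Hence $\ker L=\R L\oplus H_0$.

\begin{lemma}\label{lem:example}
For the collection $\fL=(L)$, we have $\Veff+\Vdeg=\R L$.
\end{lemma}

\begin{proof}
A prime divisor killed by $L$ is a fiber, so $\Veff=\R L$. Let $(P,Q)$ be a degenerate pair of nef classes on a K\"ahler modification $\mu:\widetilde M\to M$. We write $L$ also for $\mu^*L$. By Lemma~\ref{lem:positive}(2), $L(P-Q)=0$, and so $LP^2=LPQ=LQ^2=0$.

Suppose that $LP=0$, so that $LQ=0$ too. Apply Lemma~\ref{lem:hodge} with $y=L$ to a K\"ahler class on $\widetilde M$, whose kernel is zero. It gives $P,Q\in\R L$, as required.

Suppose now that $LP\neq0$. For the form $q_P$, the class $L$ is isotropic and is not in the radical. The classes $P$ and $Q$ are orthogonal to $L$ and have nonnegative square. By Lemma~\ref{lem:hodge},
\begin{equation}\label{eq:proportional}
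P(P-Q)\in\R\,PL.
\end{equation}
Since $\mu_*(P-Q)\in\ker L$, we can write
\[
P-Q=rL+\mu^*u+\{E\},
\]
with $u\in H_0$ and $E$ a $\mu$-exceptional real divisor. Then $L\{E\}=0$. The restriction of $E$ to a general fiber of $\widetilde M\to B$ is exceptional over $X$ and has square zero, so it is the zero divisor. Thus $E$ is supported in fibers, and $\{E\}\mu^*u=0$. Multiplying \eqref{eq:proportional} by $\mu^*u$ now gives $(\mu_*P)u^2=0$.

Write $\mu_*P=r'L+s\theta+u'$ with $u'\in H_0$. For the form $q_L$, the class $\mu^*\theta$ has positive square, while $P$ is isotropic and not in the radical. Lemma~\ref{lem:hodge} gives $sL\theta^2=LP\,\mu^*\theta\neq0$. By \eqref{eq:degrees}, it follows that $\theta u^2=0$. Hence the K\"ahler class $\eta=L+\theta$ satisfies $\eta^2u=\eta u^2=0$, which forces $u=0$. Therefore $\mu_*(P-Q)=rL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
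For $n=3$, take an integral multiple of $u_0$ and apply Lemma~\ref{lem:example}. For $n>3$, take $M\times\mathbb P^{n-3}$ with the collection $(L,h,\ldots,h)$, where $h$ is the hyperplane class. The pull-back of $u_0$ lies in the kernel. Let $\rho$ denote restriction to $M\times\{p\}$, for a general point $p$.

If $Lh^{n-3}\{D\}=0$, then $\rho\{D\}$ is the class of an effective divisor killed by $L$, so it lies in $\R L$. A K\"ahler modification $\mu$ of the product restricts to one of $M\times\{p\}$, and exceptional divisors restrict to exceptional divisors. So restriction commutes with $\mu_*$ on $(1,1)$-classes. Since $h^{n-3}$ is the class of $M\times\{p\}$, a degenerate nef pair restricts to a degenerate nef pair for $(L)$. Lemma~\ref{lem:example} gives $\rho(\Veff+\Vdeg)\subset\R L$, and $u_0\notin\R L$.
\end{proof}

\begin{remark}
On this threefold $F(L)=\R L$, by Lemma~\ref{lem:easy}(1) with $\Omega=\omega$ and Lemma~\ref{lem:hodge}. So the summand $\Vtan$ cannot be dropped from Theorem~\ref{thm:main}.
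\end{remark}

\subsection{Critical collections}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By Lemma~\ref{lem:hall}, $\LL L_I\neq0$ for all $I$. Hence Theorem~\ref{thm:main} gives $\ker\LL=\Veff+\Vmov$. An element of a summand of $\Vmov$ has the form $P-Q$, with $P,Q\in\MN\cap F(L_I)$ and $\LL\,\omega P=\LL\,\omega Q$. Lemma~\ref{lem:easy}(1) gives $\LL PQ=0$, so the pair is degenerate. Together with Lemma~\ref{lem:positive}(2), this proves (1).

For (2), Lemma~\ref{lem:hall} lets us enlarge each $I$ occurring in $\Vmov$ so that $L=L_I$ has numerical dimension $\nu=|I|+1$. Since $L\notin\ker\LL$, it is enough to prove
\begin{equation}\label{eq:goal}
F(L)\subset\Veff+\Vdeg+\R L.
\end{equation}
Write $L=f^*A$, where $f:M\to Y$ is a fibration with connected fibers onto a normal projective variety of dimension $\nu$, and $A$ is an ample $\mathbb Q$-divisor. Choose a projective resolution $\pi:Y'\to Y$ and a smooth projective modification $\mu:M'\to M$ with a morphism $g:M'\to Y'$ such that $\pi g=f\mu$. Put $H_Y=\mu_*g^*H^{1,1}(Y',\R)$.

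Let $\beta$ be a K\"ahler class on $Y'$. As $\pi^*A$ is big, the modified nef class $\mu_*g^*\beta$ lies in $F(L)$. By Lemma~\ref{lem:easy}(1), $\mu^*(\LL L)\,g^*\beta=0$. Since $\LL L\neq0$, the nef pair $(g^*\beta,\lambda\mu^*L)$ is degenerate for a suitable $\lambda\geq0$. Hence
\begin{equation}\label{eq:HY}
H_Y\subset F(L)\cap(\Vdeg+\R L).
\end{equation}

Now let $P\in\MN$ with $L-P\in\E$. Choose closed positive currents $T_1\in\mu^*P$ and $T_2\in\mu^*(L-P)$. Then $T_1+T_2=g^*\vartheta+\ii\partial\bar\partial\varphi$, where $\vartheta$ is a smooth form in $\pi^*A$. On each smooth fiber of $g$, the function $\varphi$ is plurisubharmonic or identically $-\infty$, hence constant. So $T_1+T_2$ is a pull-back over the set $Y^\circ$ of regular values of $g$. By positivity, $T_1$ is annihilated there by contraction with vertical vector fields. As $T_1$ is closed and the fibers are connected, $T_1=g^*T_0$ over $Y^\circ$ for some current $T_0$.

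Up to a positive constant, $T_0$ equals $g_*(T_1\wedge\omega'^{\,n-\nu})$, where $\omega'$ is a K\"ahler form on $M'$. This formula extends $T_0$ to a closed positive current on $Y'$. By the support theorem, $T_1-g^*T_0$ is a real divisor lying over $Y'\setminus Y^\circ$. Consequently
\[
P-\{E\}\in H_Y
\]
for a real divisor $E$ on $M$, no component of which dominates $Y$.

By \eqref{eq:HY}, $\{E\}\in F(L)$. Let $h$ be a very ample class on $M$. Lemma~\ref{lem:easy}(1) gives $L^{\nu-1}h^{n-\nu-1}\{E\}^2=0$. Cut $M$ by the pull-backs of $\nu-1$ general members of a very ample multiple of $A$, and by $n-\nu-1$ general members of $h$. The result is a smooth surface fibered over a curve, on which $E$ restricts to a vertical divisor of square zero. By Zariski's lemma, this restriction is a combination of full fibers. Thus, over the generic point of each prime divisor $\Gamma\subset Y$, the divisor $E$ is a multiple $c_\Gamma f^*\Gamma$.

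Let $\Gamma'\subset Y'$ be the strict transform of $\Gamma$. Every component $D$ of $E-\sum c_\Gamma\mu_*g^*\Gamma'$ satisfies $\dim f(D)\leq\nu-2$. Therefore $L^{|I|}\{D\}=0$, and so $\LL\{D\}=0$. We conclude that $P\in H_Y+\Veff$. With \eqref{eq:HY}, this proves \eqref{eq:goal}.
\end{proof}

\end{document}
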